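\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainresult}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\ra{\rightarrow}
\def\dra{\dashrightarrow}
\def\co{\colon\thinspace}
\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\pa{\partial}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

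\title[The moduli space of quintic surfaces]{The rationality of the moduli space of quintic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $40$-dimensional moduli space of smooth quintic surfaces in $\PP^3$ is rational. A general quintic form is annihilated by a unique, up to scaling, trace-free differential operator of order two with linear coefficients, and this makes the moduli space birational to a $\PP^{20}$-bundle over the moduli space of such operators. We also show that the second component of Horikawa's moduli space of surfaces with $K^2=5$, $p_g=4$ and $q=0$ is rational.
\end{abstract}

\maketitle

\section{Introduction}

This note has two aims. The first is to prove that the moduli space of quintic surfaces is a rational variety. The second is to determine the birational type of the whole moduli space of surfaces that have the numerical invariants of a quintic.

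Whether the moduli space of hypersurfaces of degree $d$ in $\PP^n$ is rational is a classical question of invariant theory; see \cite{Dol87} and \cite[Section 2.4]{Bea16}. The answer is affirmative for $n=1$ by work of Bogomolov and Katsylo, and for $n=2$ outside an explicit finite list of degrees \cite{SB88, Kat89, BvB10, BvBK09}. Far less is available for $n\geq 3$. In the account of known cases given by B\"ohning and Graf von Bothmer \cite[Section 1]{BvB10}, the only entry with $n\geq 3$ and $d\geq 3$ is that of cubic surfaces, which goes back to Clebsch and Salmon. These authors suggest that surfaces of large degree should be within reach of their methods. They also point out that uniform methods seem to require large degree, and they offer no prediction for small $d$.

We settle the case $n=3$, $d=5$, which is the lowest degree in which a smooth surface in $\PP^3$ is of general type. Let $U$ be the space of linear forms in four variables, and set
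\[
V:=\Sym^5U, \qquad G:=\PGL(U).
\]
A smooth quintic is canonically embedded, so two smooth quintics are isomorphic exactly when they are projectively equivalent. Their moduli space $M$ therefore has function field $\CC(\PP V)^G$ and dimension $55-15=40$.

Consider differential operators $\sum_i x_iD_i$, where $x_1,\dots,x_4$ is a basis of $U$ and each $D_i$ is a quadratic form in the partial derivatives. The trace-free ones form a representation $R$ of $\GL(U)$ of dimension $36$; see Section \ref{S:operators}. Such an operator takes quintics to quartics, and quartics form a space of dimension $35$. Hence every quintic is annihilated by a non-zero element of $R$. We prove:

\begin{mainresult}
The moduli space $M$ of smooth quintic surfaces in $\PP^3$ is rational. More precisely, the annihilator in $R$ of a general quintic is a line, and the resulting map $\PP V\dra \PP R$ is birationally a $\PP^{20}$-bundle. If $B$ is a variety with function field $\CC(\PP R)^G$, then $M$ is birational to $B\times\PP^{20}$, and $B\times \PP^{16}$ is rational.
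\end{mainresult}

The proof has three steps. In Proposition \ref{P:regular-pair} we find an operator and a quintic annihilated by it at which two rank conditions hold. A symmetry of order five reduces this to a calculation that is printed in full. The projective bundle structure is deduced in Proposition \ref{P:bundle}, and the rationality of $B\times\PP^{16}$ is Corollary \ref{C:stable}. The steps are combined in Section \ref{S:proof-main-theorem}.

Quintics are dense in one of the two components of a larger moduli space, which was described by Horikawa \cite{Hor75}. The other component is much easier to handle, and we obtain:

\begin{theorem}\label{T:numerical}
Both irreducible components of the moduli space of minimal surfaces of general type with $K^2=5$, $p_g=4$ and $q=0$ are rational.
\end{theorem}

The proof of Theorem \ref{T:numerical} is given in Section \ref{S:numerical}.

\begin{remark}
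Fibering a representation by the kernel of an equivariant bilinear map is the \emph{double bundle method} of Bogomolov and Katsylo \cite{BK85}. It was applied to plane curves in \cite{Kat89} and \cite{BvBK09}, and the formal part of our argument follows \cite[Section 2]{BvBK09}. What we contribute is a bilinear map suited to quintic surfaces, and the verification of the hypotheses of the method for it.
\end{remark}

\subsection{Preliminaries}
The ground field is $\CC$. Projective spaces and projective bundles parameterize lines.

\subsubsection{The no-name lemma}
An action of a linear algebraic group on an irreducible variety is \emph{generically free} if the points of a dense open subset have trivial stabilizers. We use the following standard result; see \cite{BK85}, \cite{Dol87} and \cite[Section 4.3]{CGR06}.

\begin{lemma}[No-name lemma]\label{L:no-name}
Let a linear algebraic group $H$ act generically freely on an irreducible variety $X$, and let $\cE$ be an $H$-equivariant vector bundle of rank $r$ on $X$. Then $\cE$ has $r$ invariant rational sections that form a basis of the general fiber. In particular, $\CC(\cE)^H$ and $\CC(\PP\cE)^H$ are purely transcendental extensions of $\CC(X)^H$, of transcendence degrees $r$ and $r-1$, respectively.
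\end{lemma}

\subsubsection{Numerical quintics}
The next result is needed only for Theorem \ref{T:numerical}. Let $s,t$ be affine coordinates on the two factors of $\PP^1\times\PP^1$. Let $\Gamma$ be the ruling $s=0$, and let $p_0,p_\infty\in\Gamma$ be the points $t=0$ and $t=\infty$.

\begin{prop}[Horikawa \cite{Hor75}]\label{P:Horikawa}
The moduli space of minimal surfaces of general type with $K^2=5$, $p_g=4$ and $q=0$ has two irreducible components, each of dimension $40$. Their general members are the following.
\begin{enumerate}
\item[(I)] Smooth quintic surfaces.
\item[(IIa)] Minimal models of double covers of $\PP^1\times\PP^1$ branched along $\Gamma+C$, where $C$ is a general curve of degree $7$ in $s$ and degree $6$ in $t$ with triple points at $p_0$ and $p_\infty$. The double cover, followed by the Segre embedding, is the canonical map of the surface.
\end{enumerate}
\end{prop}

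\section{Differential operators annihilating a quintic}\label{S:computation}

This section contains all the computations with quintic forms. Section \ref{S:operators} introduces the bilinear map and the rank conditions. Section \ref{S:grading} breaks these conditions into blocks of size seven, and Section \ref{S:ranks} verifies them.

\subsection{Trace-free operators}\label{S:operators}
Let $\pa_1,\dots,\pa_4\in U^\vee$ be the basis dual to $x_1,\dots,x_4$. We regard an element $u=\sum_i x_i\otimes D_i$ of $U\otimes\Sym^2U^\vee$ as the differential operator $f\mapsto \sum_i x_iD_i(f)$. The contraction
\[
\tr\co U\otimes\Sym^2U^\vee\ra U^\vee, \qquad \tr(x_i\pa_j\pa_k)=\delta_{ij}\pa_k+\delta_{ik}\pa_j,
\]
is surjective and $\GL(U)$-equivariant. Set $R:=\ker(\tr)$ and $W:=\Sym^4U$. Then
\[
\dim V=56, \qquad \dim R=40-4=36, \qquad \dim W=35,
\]
and applying an operator to a form gives a $\GL(U)$-equivariant bilinear map
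\[
R\times V\ra W, \qquad (u,f)\mapsto u(f).
\]
For $f\in V$, we write $R(f):=\{u(f)\mid u\in R\}$.

\begin{definition}
A pair $(u,f)\in R\times V$ is \emph{regular} if
\[
u(f)=0, \qquad u(V)=W, \qquad R(f)=W.
\]
\end{definition}

\begin{prop}\label{P:regular-pair}
There exists a regular pair.
\end{prop}

The proof occupies the rest of this section.

\subsection{A grading modulo five}\label{S:grading}
Rename the variables $x,y,z,w$ and give them the weights
\[
1,\ 2,\ 4,\ 3\ \in\ \ZZ/5,
\]
in this order. The derivatives $\pa_x,\pa_y,\pa_z,\pa_w$ receive the opposite weights. Denote by $V_i$, $R_i$, $W_i$ the subspaces of weight $i$. An operator in $R_i$ maps $V_j$ to $W_{i+j}$.

Let $\sigma\in\GL(U)$ be the cyclic permutation $x\mapsto y\mapsto z\mapsto w\mapsto x$. It multiplies weights by $2$, and so permutes the four non-zero weights transitively.

If $\zeta$ is a primitive fifth root of unity, then $\sum_i\zeta^i\dim W_i$ is the coefficient of $T^4$ in
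\[
\prod_{i=1}^4\frac{1}{1-\zeta^iT}=\frac{1-T}{1-T^5},
\]
which is zero. Thus every $W_i$ has dimension $7$, and we have
\begin{align}
W_0&=\langle x^3y,\ y^3z,\ z^3w,\ xw^3,\ x^2z^2,\ y^2w^2,\ xyzw\rangle, \label{E:W0}\\
W_1&=\langle x^3w,\ xyz^2,\ yw^3,\ x^2y^2,\ xzw^2,\ y^2zw,\ z^4\rangle. \label{E:W1}
\end{align}

The operator in our regular pair will be
\[
u_0:=y\pa_x^2+z\pa_y^2+w\pa_z^2+x\pa_w^2.
\]
It is trace-free, has weight $0$, and commutes with $\sigma$.

\begin{remark}
The space $R$ can also be viewed as the space of quadratic vector fields on $U$ with zero divergence, so that a general point of $\PP R$ is a foliation by curves of degree two on $\PP U$. In these terms $u_0$ is the three-dimensional version of Jouanolou's example \cite{Jou79}.
\end{remark}

\subsection{Rank computations}\label{S:ranks}

\begin{lemma}\label{L:operator}
We have $u_0(V)=W$.
\end{lemma}
\begin{proof}
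The image of $u_0$ is preserved by $\sigma$, so it is enough to show that it contains $W_0$ and $W_1$. The identities
\[
u_0(x^5)=20x^3y, \qquad u_0(xyz^3)=6xyzw, \qquad u_0(x^2y^2z)=2y^3z+2x^2z^2
\]
and their translates under $\sigma$ show that the image contains every monomial in \eqref{E:W0}. The identities
\begin{align*}
u_0(x^4y)&=12x^2y^2, & u_0(x^3z^2)&=2x^3w+6xyz^2,\\
u_0(zw^4)&=12xzw^2, & u_0(yz^2w^2)&=2yw^3+2xyz^2,\\
u_0(y^4w)&=12y^2zw, & u_0(y^2z^3)&=2z^4+6y^2zw,\\
u_0(xy^3z)&=6xyz^2
\end{align*}
show that it contains every monomial in \eqref{E:W1}.
\end{proof}

We look for the quintic in the vector space
\[
Z:=\{f\in V_0\mid u_0(f)=0\},
\]
which is preserved by $\sigma$. Consider the quintics of weight $0$
\[
g:=\tfrac12(x^2y^2z-xz^2w^2)+\tfrac1{20}(w^5-y^5), \qquad h:=xyz^3-yzw^3.
\]
They belong to $Z$, because
\begin{align*}
u_0(g)&=(y^3z+x^2z^2)-(xw^3+x^2z^2)+xw^3-y^3z=0,\\
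u_0(h)&=6xyzw-6xyzw=0.
\end{align*}
Hence $Z$ contains
\begin{align*}
f_0&:=g+h=\tfrac12(x^2y^2z-xz^2w^2)+\tfrac1{20}(w^5-y^5)+xyz^3-yzw^3,\\
f_1&:=g+\sigma g=\tfrac12(x^2y^2z-xz^2w^2+y^2z^2w-x^2yw^2)+\tfrac1{20}(x^5-y^5-z^5+w^5).
\end{align*}

\begin{lemma}[Weight zero]\label{L:weight-zero}
We have $R_0(f_0)=W_0$.
\end{lemma}
\begin{proof}
The seven operators below have weight $0$. They are trace-free, since none of them differentiates with respect to the variable by which it multiplies. We compute:
\begin{align*}
y\pa_x^2(f_0)&=y^3z,\\
z\pa_y^2(f_0)&=x^2z^2-y^3z,\\
z\pa_x\pa_w(f_0)&=-z^3w,\\
w\pa_x\pa_y(f_0)&=2xyzw+z^3w,\\
w\pa_z^2(f_0)&=-xw^3+6xyzw,\\
x\pa_y\pa_z(f_0)&=x^3y+3x^2z^2-xw^3,\\
y\pa_z\pa_w(f_0)&=-3y^2w^2-2xyzw.
\end{align*}
On each line the first monomial is new, and the others have appeared first on earlier lines. These seven quartics are therefore a basis of $W_0$.
\end{proof}

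\begin{lemma}[Weight one]\label{L:weight-one}
We have $R_1(f_1)=W_1$.
\end{lemma}
\begin{proof}
The operators $x\pa_y\pa_w$, $y\pa_w^2$, $w\pa_x^2$ and $z\pa_x\pa_y$ have weight $1$ and are trace-free. They give the following elements of $R_1(f_1)$:
\begin{align*}
e_1&:=x\pa_y\pa_w(f_1)=xyz^2-x^3w,\\
e_2&:=y\pa_w^2(f_1)=yw^3-xyz^2-x^2y^2,\\
e_3&:=w\pa_x^2(f_1)=x^3w-yw^3+y^2zw,\\
e_4&:=z\pa_x\pa_y(f_1)=2xyz^2-xzw^2.
\end{align*}
The operators $x\pa_x\pa_z$, $y\pa_y\pa_z$, $w\pa_w\pa_z$ and $z\pa_z^2$ also have weight $1$, and their traces are $\pa_z$, $\pa_z$, $\pa_z$ and $2\pa_z$. Since
\[
\pa_z f_1=\tfrac12x^2y^2-xzw^2+y^2zw-\tfrac14z^4,
\]
their trace-free combinations give three more elements of $R_1(f_1)$:
\begin{align*}
e_5&:=(y\pa_y-x\pa_x)\pa_z(f_1)=2y^2zw+xzw^2,\\
e_6&:=(x\pa_x-w\pa_w)\pa_z(f_1)=x^2y^2+xzw^2-y^2zw,\\
e_7&:=(z\pa_z-2x\pa_x)\pa_z(f_1)=-z^4-2x^2y^2+xzw^2+y^2zw.
\end{align*}
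Now $e_1+e_2+e_3+e_6=xzw^2$. Using $e_4,e_5,e_6,e_1,e_2,e_7$ in this order, we find that $R_1(f_1)$ also contains $xyz^2$, $y^2zw$, $x^2y^2$, $x^3w$, $yw^3$ and $z^4$. These are all the monomials in \eqref{E:W1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:regular-pair}]
For $i\in\ZZ/5$, set $Z_i:=\{f\in Z\mid R_i(f)=W_i\}$. This is a Zariski open subset of $Z$, and $\sigma(Z_i)=Z_{2i}$. By Lemmas \ref{L:weight-zero} and \ref{L:weight-one}, the sets $Z_0$ and $Z_1$ are non-empty. Hence all five are non-empty. As $Z$ is a vector space, they have a common element $f$. It satisfies $u_0(f)=0$ and $R(f)=W$, and so the pair $(u_0,f)$ is regular by Lemma \ref{L:operator}.
\end{proof}

\section{Birational geometry of the moduli space}

We now pass from the regular pair to the quotient of $\PP V$. Consider the $G$-invariant open sets
\[
X:=\{[u]\in\PP R\mid u(V)=W\}, \qquad Y:=\{[f]\in\PP V\mid R(f)=W\}.
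\]
Both are non-empty by Proposition \ref{P:regular-pair}. The kernels of the surjections $u\co V\ra W$ form a subbundle
\[
\cL\subset V\otimes\cO_X
\]
of rank $56-35=21$, which is $\GL(U)$-equivariant. For $[f]\in Y$, the kernel of the surjection $R\ra W$, $u\mapsto u(f)$, is a line. This defines a $G$-equivariant morphism $\phi\co Y\ra\PP R$.

\begin{prop}\label{P:bundle}
The projection $\PP\cL\ra\PP V$ is birational and $G$-equivariant. It identifies $\phi$ with the bundle map $\PP\cL\ra X$.
\end{prop}
\begin{proof}
Let $I:=\{([u],[f])\in X\times Y\mid u(f)=0\}$. This is the set of regular pairs up to scaling, so it is non-empty. It is an open subset of the irreducible variety $\PP\cL$, namely the preimage of $Y$. It is also the graph of the restriction of $\phi$ to the open subset $\phi^{-1}(X)$ of $\PP V$. Thus the projection maps a dense open subset of $\PP\cL$ isomorphically onto a dense open subset of $\PP V$, with inverse $[f]\mapsto(\phi([f]),[f])$.
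\end{proof}

\subsection{Stabilizers of operators}
In order to descend $\PP\cL$ to the quotient, we need to know that a general operator has no symmetries.

\begin{lemma}\label{L:eigenspaces}
Let $\gamma\in\GL(U)$ be non-scalar, and either semisimple or unipotent. Then every eigenspace of $\gamma$ on $R$ has dimension at most $23$.
\end{lemma}
\begin{proof}
Let $\SL(2)\subset\GL(U)$ act on the first two vectors of a basis, and write $[m]$ for its irreducible representation of dimension $m$. We have
\[
U\simeq U^\vee\simeq[2]+2[1], \qquad \Sym^2U^\vee\simeq[3]+2[2]+3[1].
\]
The Clebsch--Gordan rule gives $U\otimes\Sym^2U^\vee\simeq[4]+4[3]+8[2]+8[1]$. Removing a copy of $U^\vee$, we obtain
\begin{equation}\label{E:strings}
R\simeq[4]+4[3]+7[2]+6[1].
\end{equation}

Suppose that $\gamma$ is semisimple. Choose the basis so that $\gamma=\operatorname{diag}(t_1,t_2,t_3,t_4)$ with $t_1\neq t_2$. Decompose $R$ into irreducible representations of $\GL(2)\times\GL(1)\times\GL(1)$. Their dimensions are those in \eqref{E:strings}. On a summand of dimension $m$, the eigenvalues of $\gamma$ form a geometric progression with ratio $t_1/t_2\neq1$. Consecutive terms differ, so no value occurs more than $\lceil m/2\rceil$ times. An eigenspace therefore has dimension at most $2+4\cdot2+7+6=23$.

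Suppose that $\gamma$ is unipotent. The closure of its conjugacy class contains a non-trivial unipotent element of $\SL(2)$. By \eqref{E:strings}, the fixed space of that element has dimension $1+4+7+6=18$. By upper semicontinuity, the fixed space of $\gamma$ has dimension at most $18$.
\end{proof}

\begin{prop}\label{P:free}
The actions of $G$ on $\PP R$ and of $\GL(U)$ on $R$ are generically free.
\end{prop}
\begin{proof}
A non-trivial closed subgroup of $G$ contains an element of prime order or a non-trivial unipotent element. Such elements form countably many conjugacy classes in $G$, each of dimension at most $\dim G-\operatorname{rank}G=12$. By Lemma \ref{L:eigenspaces}, each of these elements has a fixed locus of dimension at most $22$ in $\PP R$. Hence the points with non-trivial stabilizer lie in a countable union of subvarieties of dimension at most $12+22=34$. Since $\dim\PP R=35$, the points with trivial stabilizer are dense. They form a constructible set, which therefore contains a dense open subset.

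It follows that the stabilizer in $\GL(U)$ of a general $u\in R$ consists of scalars. A scalar $t$ acts on $R\subset U\otimes\Sym^2U^\vee$ by $t^{-1}$, so this stabilizer is trivial.
\end{proof}

Recall that $B$ denotes a variety with function field $\CC(\PP R)^G=\CC(R)^{\GL(U)}$. By Proposition \ref{P:free}, it has dimension $20$.

\begin{corollary}\label{C:stable}
The variety $B\times\PP^{16}$ is rational.
\end{corollary}
\begin{proof}
We compute the field $\CC(R\oplus U^{\oplus4})^{\GL(U)}$ in two ways. First, regard $R\oplus U^{\oplus4}$ as a vector bundle of rank $16$ over $R$. By Proposition \ref{P:free} and Lemma \ref{L:no-name}, the field is isomorphic to $\CC(B\times\PP^{16})$. Second, $\GL(U)$ acts simply transitively on the open subset of $U^{\oplus4}$ consisting of bases. Fixing a basis identifies the same field with $\CC(R)$.
\end{proof}

\subsection{Proof of Main Theorem}\label{S:proof-main-theorem}
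The assertions about the annihilator of a general quintic and about the map $\PP V\dra\PP R$ follow from Proposition \ref{P:bundle}, which also gives
\[
\CC(M)=\CC(\PP V)^G\simeq\CC(\PP\cL)^G.
\]

The center of $\SL(U)$ acts non-trivially on $\cL$, so we twist before applying Lemma \ref{L:no-name}. Let $\cO_X(-1)\subset R\otimes\cO_X$ be the tautological line bundle, and set
\[
\cE:=\cL\otimes\cO_X(-1)\subset(V\otimes R)\otimes\cO_X.
\]
A scalar $t$ acts on $V\otimes R$ by $t^5\cdot t^{-1}=t^4$. The center of $\SL(U)$ therefore acts trivially on $\cE$, and $\cE$ is a $G$-equivariant vector bundle of rank $21$. Moreover, $\PP\cE\simeq\PP\cL$ as $G$-varieties.

By Proposition \ref{P:free} and Lemma \ref{L:no-name}, the field $\CC(\PP\cE)^G$ is purely transcendental of transcendence degree $20$ over $\CC(X)^G=\CC(B)$. Thus $M$ is birational to $B\times\PP^{20}$, and hence to $(B\times\PP^{16})\times\PP^4$. The latter is rational by Corollary \ref{C:stable}. \qed

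\subsection{Numerical quintics}\label{S:numerical}
By Proposition \ref{P:Horikawa} and Main Theorem, the following statement completes the proof of Theorem \ref{T:numerical}.

\begin{prop}
The component of type $\mathrm{(IIa)}$ is rational.
\end{prop}
\begin{proof}
The equations of the curves $C$ in Proposition \ref{P:Horikawa} are the general elements of the $44$-dimensional vector space
\[
N:=\Bigl\{F=\sum F_{i,j}s^it^j \ \Big\vert\ 0\leq i\leq7,\ \ 0\leq j\leq6,\ \ \vert j-3\vert\leq i\Bigr\}.
\]
The double cover is determined by the surface, because it is given by the canonical map. Conversely, a double cover of $\PP^1\times\PP^1$ is determined by its branch curve. Hence two of these surfaces are isomorphic exactly when their branch curves are equivalent under $\Aut(\PP^1\times\PP^1)$. Such an equivalence preserves the pair $\{p_0,p_\infty\}$ of quadruple points of the branch curve, and so has the form
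\[
s\mapsto\frac{as}{1+cs}, \qquad t\mapsto bt^{\pm1}.
\]
The function field of the component is thus $\CC(N)^H$, where $H$ is generated by three subgroups:
\begin{enumerate}
\item the torus $T$ that rescales $s$, $t$ and $F$;
\item the involution $\iota$ that exchanges $F_{i,j}$ and $F_{i,6-j}$;
\item the additive group acting by $F(s,t)\mapsto(1+cs)^7F\bigl(s/(1+cs),t\bigr)$.
\end{enumerate}

The additive group is normal in $H$. It fixes $F_{0,3}$ and replaces $F_{1,3}$ by $F_{1,3}+7cF_{0,3}$. Its general orbit therefore meets the hyperplane $N':=\{F_{1,3}=0\}$ in exactly one point. Since $N'$ is preserved by $T$ and $\iota$, we get
\[
\CC(N)^H\simeq\bigl(\CC(N')^T\bigr)^{\iota}.
\]

The $T$-invariant Laurent monomials in the coordinates $F_{i,j}$ of $N'$ form a lattice on which $\iota$ acts, and any basis of this lattice freely generates the field $\CC(N')^T$. Every integral representation of $\ZZ/2$ is a direct sum of trivial, sign and regular representations. So we can choose a basis whose members are fixed, inverted, or exchanged in pairs by $\iota$. Replace each inverted generator $m$ by $(1-m)/(1+m)$, and each exchanged pair by its sum and difference. We obtain free generators $\alpha_1,\dots,\alpha_k,\beta_1,\dots,\beta_l$ with $\iota(\alpha_i)=\alpha_i$ and $\iota(\beta_j)=-\beta_j$. The fixed field of $\iota$ is then freely generated by the $\alpha_i$ and the products $\beta_1\beta_j$.
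\end{proof}

\section{Concluding remarks}

The proof of Main Theorem rests on the equality $\dim R=\dim\Sym^4U+1$, which is special to degree five. For surfaces of degree $d$, the same operators give a map $R\ra\Sym^{d-1}U$. For $d\geq6$ its target is larger than $R$, so the dimension count no longer provides an annihilating operator. For $d=4$ its kernel has dimension at least $16$, so no operator is singled out. In particular, our argument says nothing about the moduli space of quartic surfaces, which \cite{BvB10} lists among the simplest unsolved cases.

\end{document}
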